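# Parallel Negative-Weight Single-Source Shortest Paths Below Square-Root Span

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that Single-Source Shortest Paths (SSSP) in directed graphs with negative-weight edges can be solved with $m^{1+o(1)}$ work and span $O(n^{1/2-c})$, for an absolute constant $c>0$.

Fischer, Haeupler, Latypov, Roeyskoe and Sulser solve this problem with $\tilde O(m)$ work and span $n^{1/2+o(1)}$. Later work lowered the span on non-sparse graphs. On sparse graphs, the exponent $1/2$ remained the best known with almost-linear work, even for reachability.

Our randomized algorithm lowers this exponent at every density. With $\tilde O(m)$ work, it also improves the best known span by a polynomial factor whenever $m\ge n^{1+\Omega(1)}$. The analysis rests on a power-saving bound for Stein's tripod packing problem, which we prove by an entropy argument.

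## 1 Introduction

This paper gives an almost-linear-work algorithm for negative-weight SSSP whose span is polynomially smaller than $\sqrt n$ on all directed graphs.

An instance of SSSP has $n$ vertices, $m\ge n$ edges, a source, and integer weights of absolute value $n^{O(1)}$. A solution is a shortest-path tree or a negative cycle. Bernstein, Nanongkai and Wulff-Nilsen [BNW22] solved the sequential problem in near-linear time. Improving on [ABC+24], Fischer, Haeupler, Latypov, Roeyskoe and Sulser [FHL+25] reduced the parallel problem to nonnegative weights with polylogarithmic overhead. This gave work $\tilde O(m)$ and span $n^{1/2+o(1)}$.

That span is inherited from the nonnegative case, where the main steps have been:

- the reachability algorithm of Fineman [Fin18], with near-linear work and span $\tilde O(n^{2/3})$, which Jambulapati, Liu and Sidford [JLS19] improved to $n^{1/2+o(1)}$;
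- its extensions to approximate distances [CFR20] and exact distances [RHM+23, CF23];
- the algorithms of Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak [ABPS26], which have smaller span on non-sparse graphs;
- the algorithm of Hoppenworth, Li, Mahabadi and Tarnawski [HLMT26], which computes exact distances with work $\tilde O(m)$ and span $n^{1/2+o(1)}(n/m)^{1/(2\omega-2)}$, matching the reachability bound of [ABPS26].

Here $\omega\in(2,3]$ is any constant larger than the exponent of matrix multiplication. Together with [FHL+25], the last bound is the state of the art for negative weights. It is still $n^{1/2+o(1)}$ on sparse graphs. Near-linear-size shortcut sets and hopsets with hopbound $\tilde O(n^{1/3})$ exist [KP22, BW23], but their known constructions take polynomially more than linear time.

### 1.1 Our Contribution

**Theorem 1.1 (Span Below the Square Root).** *There is an absolute constant $c>0$ and a randomized parallel algorithm that solves Negative-Weight SSSP with high probability, with work $m\cdot2^{O(\sqrt{\log n})}$ and span $O(n^{1/2-c})$.*

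To our knowledge this is new already for reachability. The algorithm does not use fast matrix multiplication. With matrix multiplication we also improve on [HLMT26] at near-linear work.

**Theorem 1.2 (Near-Linear Work).** *For every constant $\delta>0$, Negative-Weight SSSP can be solved with high probability with work $\tilde O(m)$ and span $O(n^{1/2+\delta}(n/m)^{\xi})$, where*
$$\xi=\frac1{2\omega-2}+c\cdot\frac{\omega-2}{\omega-1}.$$

The constant $c$ is small, and we do not compute it. For $m=n^{1+o(1)}$, our improvement in span costs a subpolynomial factor in work, and we do not know how to remove that factor.

Both theorems follow from a new way to cover a graph by small overlapping vertex sets. Its analysis leads to a classical extremal problem. A *tripod packing* is a finite set $T\subseteq\mathbb Z^3$ such that, whenever two distinct points agree in one coordinate, one of them is strictly larger in both other coordinates.

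**Theorem 1.3 (Tripod Packings).** *There is a constant $\eta>0$ such that every tripod packing in $\{1,\dots,N\}^3$ has $O(N^{2-\eta})$ points.*

The problem goes back to Stein. The best previous bound we know is $N^2/\exp(\Omega(\log^*N))$; see [Tis07, GL21]. Gowers and Long [GL21] proved a power saving for the more restrictive 2-increasing sequences and left the general case open.

**Paper Structure.** Section 2 collects known tools and adapts them to our setting. Section 3 proves Theorem 1.3 and derives a covering lemma for partial orders. Section 4 uses that lemma to cut graphs, and Section 5 proves Theorems 1.1 and 1.2.

## 2 Preliminaries

We work in the PRAM model. Logarithms are binary, $[k]=\{1,\dots,k\}$, and $\|G\|$ is the number of vertices plus edges of $G$. Paths are simple, and among parallel edges we keep only the lightest.

The symbol $n$ refers to the input graph, which we assume is large. Even inside a subgraph, $\tilde O$ hides powers of $\log n$, and *with high probability* (w.h.p.) means with failure probability an arbitrarily small fixed power of $1/n$. The letter $C$ denotes a sufficiently large constant.

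### 2.1 Known Reductions

**Lemma 2.1 (Negative Weights [FHL+25]).** *Suppose nonnegative SSSP has a parallel algorithm with superadditive work $\mathsf W(n,m)$ and monotone span $\mathsf S(n,m)$. Then Negative-Weight SSSP has a randomized algorithm with work $\tilde O(\mathsf W(n',m'))$ and span $\tilde O(\mathsf S(n',m'))$, where $n'=\tilde O(n)$ and $m'=\tilde O(m)$.*

**Lemma 2.2 (Exact Distances [RHM+23]).** *Nonnegative SSSP reduces, with $\tilde O(m)$ work and polylogarithmic span, to polylogarithmically many computations of $(1+\Theta(1/\log n))$-approximate single-source distances in digraphs with $O(n)$ vertices and $O(m)$ edges.*

By scaling and rounding, the weights in these approximate instances may be taken to be positive, polynomially bounded integers.

**Lemma 2.3 (Approximate All-Pairs Distances [Zwi02]).** *For such weights and $\varepsilon\ge1/\mathrm{polylog}\,n$, all distances in a $k$-vertex digraph can be overestimated within a factor $1+\varepsilon$ with work $\tilde O(k^\omega)$ and polylogarithmic span.*

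The span bound holds because Zwick's algorithm consists of polylogarithmically many integer matrix products with polylogarithmic-length entries.

### 2.2 Cells and Thin Paths

From now on weights are positive integers. A *search* of radius $r\ge1$ finds all distances up to $r$ from or to one vertex. Processing the nonempty distance layers in order takes work $\tilde O(\|G\|)$ and span $\tilde O(r)$ [KS97].

Fix a positive integer $R$. Intervals of radii always consist of integers.

**Definition 2.4 (Thin Path).** A vertex $z$ is a *bridge* of a path $P$ if $\mathrm{dist}(P,z)\le5R$ and $\mathrm{dist}(z,P)\le5R$. The path is *$\theta$-thin* if $w(P)\le R$ and it has at most $\theta$ bridges.

A subpath of a $\theta$-thin path is $\theta$-thin in every induced subgraph containing it. Every vertex of $P$ is a bridge, so there are no $\theta$-thin paths for $\theta<1$.

**Definition 2.5 (Cutting).** A *cutting* is a family of vertex sets, called *cells*. Its *overlap* is the largest number of cells containing one vertex. A *piece* is a subpath that lies in one cell or is a single vertex. The *number of pieces* of $P$ is the least number of pieces covering its vertices.

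Such a cover can always be trimmed to a partition. Our cutting procedures drop any cell that exceeds its size bound, and they return nothing if they exceed their work or span bound. A path has at most $n$ pieces, so we ignore low-probability failures when bounding the expected number of pieces.

### 2.3 Pivots and Labels

We use the pivot labels of [Fin18, JLS19], with the random radii of [CFR20]. For a radius $r$, write $u\to v$ if $\mathrm{dist}(u,v)\le r$, and put
$$\mathrm{In}(v)=\{u:u\to v\},\qquad \mathrm{Out}(v)=\{u:v\to u\}.$$

A *$(U,\theta,r)$-labeling* makes each vertex of $U$ a *pivot* independently with probability $\min(1,C\log n/\theta)$. The *in-label* of $v$ is the set of pivots in $\mathrm{In}(v)$, its *out-label* is the set of pivots in $\mathrm{Out}(v)$, and its *label* is the pair. Two searches per pivot compute all labels. We order labels by $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$.

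An edge $(u,v)$ *violates* $p$ if $p\in\mathrm{In}(u)\setminus\mathrm{In}(v)$ or $p\in\mathrm{Out}(v)\setminus\mathrm{Out}(u)$. Labels are nondecreasing along edges that violate no pivot.

**Observation 2.6.**

(a) *W.h.p. there are $\tilde O(1+|U|/\theta)$ pivots, and any $u,v$ with equal in-labels satisfy $|(\mathrm{In}(u)\triangle\mathrm{In}(v))\cap U|\le\theta$. The same holds for out-labels.*

(b) *Let $r$ be uniform among $R$ consecutive integers. For a fixed vertex $p$ and path $P$, the expected number of edges of $P$ violating $p$ is at most $2w(P)/R$. Hence, if $w(P)\le R$, the truth values of $p\to v$ and $v\to p$ change $O(1)$ times in expectation as $v$ moves along $P$.*

*Proof.* For (a), a Chernoff bound controls the number of pivots, and any fixed subset of $U$ with more than $\theta$ vertices contains a pivot w.h.p. For (b), the triangle inequality shows that each kind of violation occurs at an edge $e$ for at most $w(e)$ values of $r$. ∎

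### 2.4 Square-Root Cuttings

This subsection recasts the square-root bound of [JLS19, CFR20] in the form we need. Cells of bounded size with a similar guarantee appear in [HLMT26]. The first lemma combines the rounding of [CKR04] with Cohen's least-element lists [Coh97].

**Lemma 2.7 (Carving).** *With work $\tilde O(\|G\|)$ and span $\tilde O(R)$, one can partition $V(G)$ into cells, each contained in $\{v:\mathrm{dist}(v,p)<2R\}$ for some center $p\in V(G)$. Every path of weight at most $R$ has $O(\log^2n)$ pieces in expectation.*

*Proof.* Rank the vertices randomly and choose $r\in[R,2R)$ uniformly. Let $f(v)$ be the least rank in $\mathrm{Out}(v)$. The cells are the level sets of $f$.

Along a fixed nested sequence of sets, the least rank takes $O(\log n)$ values w.h.p. So we can compute $f$ by one backward search from all vertices at once, in which a vertex forwards only improvements of its least rank.

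Suppose $f$ decreases along an edge $e=(u,v)$, and $p$ attains $f(v)$. Then $\mathrm{dist}(v,p)\le r<\mathrm{dist}(u,p)$, which for fixed $p$ has probability at most $w(e)/R$. If $p$ is the $j$-th closest vertex from $v$, it must also have the least rank among the $j$ closest. That event is independent of $r$ and has probability $1/j$. Summing over $p$ and $e$, the expected number of decreases along the path is $O(\log n)$.

If $f$ is nondecreasing on a subpath $v_a,\dots,v_b$, then $f(v_i)$ is the least rank in $\bigcup_{j=i}^b\mathrm{Out}(v_j)$. For fixed $b$ these sets are nested. By a union bound over $b$, every such subpath has $O(\log n)$ pieces w.h.p. ∎

Now let $\mathcal B$ be a family of disjoint vertex sets, called *boxes*, with union $U$. A *segment* of $P$ is a maximal subpath inside one box. Let $\mathrm{Anc}(P)$ be the set of $x\in U$ such that $\mathrm{dist}(x,v)\le3R$ for some $v\in P$ in the box of $x$.

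**Lemma 2.8 (Refinement).** *An algorithm $\mathrm{Refine}(G,\mathcal B,\theta)$ returns disjoint cells in $U$ of size at most $6\theta$. If $P$ is $\theta$-thin and has $t$ segments, then its segments have $\tilde O(t+|\mathrm{Anc}(P)|/\theta)$ pieces in total, in expectation. The work is $\tilde O((1+|U|/\theta)\|G\|)$ and the span is $\tilde O(R)$.*

*Proof.* Take a $(U,\theta,r)$-labeling with $r\in[2R,3R)$ uniform. Call two vertices *mutual* if their distance is at most $3R$ in both directions. Count the pivots mutual with each vertex. By a Chernoff bound, these counts let us delete every vertex with at least $4\theta$ mutual vertices in $U$ and keep every vertex with at most $\theta$. In particular, we keep all vertices of $P$.

Split the remainder of each box $B$ into *parts*, according to the intersection of the in-label with $B$. Apply Lemma 2.7 to the subgraph induced by each part. The work and span are as claimed.

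*Size.* Let $p$ be a center, and let $A$ be the intersection of its part with $\mathrm{In}(p)$. The cell of $p$ lies in $A$. Observation 2.6(a), applied to the box, gives $|A\setminus\mathrm{In}(x)|\le\theta$ for all $x\in A$. So at most $\theta|A|$ ordered pairs in $A$ fail the relation $\to$, and some $x\in A$ occurs in at most $2\theta$ of them. This $x$ is mutual with at least $|A|-2\theta$ vertices. It was kept, so $|A|<6\theta$.

*Pieces.* A pivot that separates consecutive vertices of a segment belongs to $\mathrm{Anc}(P)$. By Observation 2.6(b), the parts therefore split the segments into $t+\tilde O(|\mathrm{Anc}(P)|/\theta)$ subpaths in expectation. Carving multiplies this by $O(\log^2n)$. ∎

**Lemma 2.9 (Square-Root Cutting).** *An algorithm $\mathrm{SqrtCut}(G,U,\theta)$ returns disjoint cells in $U$ of size at most $6\theta$. If $P$ is $\theta$-thin and has $t$ maximal subpaths inside $U$, then these have $\tilde O(t+\sqrt{|U|/\theta})$ pieces in total, in expectation. The work and span are as in Lemma 2.8.*

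*Proof.* Let $k=\max(1,\sqrt{|U|/\theta})$. Take a $(U,k\theta,r)$-labeling with $r\in[4R,5R)$ uniform. Let $\mathcal B$ be the partition of $U$ by labels, and return $\mathrm{Refine}(G,\mathcal B,\theta)$. There are $\tilde O(k)$ pivots, so $P$ has $t+\tilde O(k)$ segments in expectation. It remains to show that $X=\mathrm{Anc}(P)$ has at most $6k\theta$ vertices.

For each $x\in X$, fix $v(x)\in P$ in the same box with $\mathrm{dist}(x,v(x))\le3R$. We count the related ordered pairs in $X$ in two ways, using Observation 2.6(a).

- Every vertex of $\mathrm{Out}(v(x))\cap X$ is a bridge of $P$. Hence $|\mathrm{Out}(x)\cap X|\le2k\theta$, and there are at most $2k\theta|X|$ related pairs.
- If $v(x')$ is no later than $v(x)$ on $P$, then $\mathrm{dist}(x',v(x))\le4R\le r$. For each $x$, all but $k\theta$ of these $x'$ also satisfy $x'\to x$. So there are at least $|X|^2/2-k\theta|X|$ related pairs.

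Together these give $|X|\le6k\theta$. ∎

The term $t$ is additive. A path can thus leave and re-enter $U$ many times while paying the square root only once.

## 3 Covering Chains in Small Intervals

An *interval* of a partial order is a set $\{z:u\le z\le v\}$. In this section we prove the following lemma; see Algorithm 1.

**Lemma 3.1 (Chain Cover).** *There is an integer constant $b\ge2$ such that the following holds for all sufficiently large integers $L$ and $W=L^b$. Given a partial order $\mathcal Y$ with at most $W^2$ elements, $\mathrm{Cover}(\mathcal Y)$ computes in time $W^{O(1)}$ a set $J$ and a family of $L$-element sets, called groups, such that:*

1. *every element is in at most three groups, and $|J|\le W^2/L$;*
2. *for every chain inside an interval of size at most $W$, the set $J$ and at most $9W/L$ groups cover all but at most $W/L$ elements of the chain.*

The algorithm maintains a family of chains called *lines*. An element is a *joint* if it lies on three lines. For an interval $I$, an element is *$I$-covered* if it lies on a line $\ell$ with $|\ell\cap I|\ge L$.

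> **Algorithm 1: Cover($\mathcal Y$)**
>
> 1. Start with no lines.
> 2. While some interval $I$ of size at most $W$ contains a chain $\ell$ of $W/L$ elements, none of them a joint or $I$-covered: add $\ell$ as a line and set $I_\ell:=I$.
> 3. Split every line into groups of $L$ consecutive elements.
> 4. Return the groups and the set $J$ of joints.

### 3.1 Overview

Everything except the bound on $|J|$ follows quickly from the greedy rule. For intuition about joints, consider a square grid with the product order. A long chain in a small interval is nearly horizontal or nearly vertical, so the grid has no room for a third direction.

A general order has no coordinates, so we create them by measuring positions along three random lines. If there were many joints, their positions would form a large tripod packing. Sampling a chain in order to hit paths that meet many chains is an idea of Kogan and Parter [KP22].

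We first bound tripod packings. Like [GL21], we induct over subconfigurations, but we use an entropy potential.

### 3.2 Formal Analysis

Let $p=(x,y,z)$ be a uniformly random point of a nonempty tripod packing. Any two coordinates determine $p$. We write $H$ for entropy and $I(\cdot\,;\cdot)$ for mutual information. For a function $F$ of $p$, put
$$\Delta(F)=H(F)-H(F\mid x)-H(F\mid y).$$

**Lemma 3.2 (Splitting).** *There is a constant $A\ge1$ such that every tripod packing with more than $A$ points has a nonconstant function $F$ with*
$$H(F\mid z)\le0.49\,H(F)+A\,\Delta(F).$$

*Proof.* Suppose not. Then for each $A=1,2,\dots$ there is a packing with more than $A$ points on which every nonconstant $F$ satisfies
$$H(F\mid z)>0.49\,H(F)+A\,\Delta(F).\tag{1}$$
We let $A\to\infty$ and pass to subsequences freely. By (1), $\Delta(F)\le o(1)$ whenever $F$ takes a bounded number of values.

*Step 1: every value of every coordinate has probability $o(1)$.* Suppose an event $E$ that fixes one coordinate has probability bounded away from zero. Let $F=p$ on $E$, and let $F$ be a fixed symbol elsewhere. Then $H(F)\to\infty$. Given either of the other two coordinates, $F$ is determined by the indicator $1_E$.

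If $E$ fixes $z$, then $\Delta(F)\ge H(F)-2$, and (1) contradicts $H(F\mid z)\le H(F)$.

If $E$ fixes $x$, then $H(F\mid x)=H(F)-H(1_E)$ and $H(F\mid y)\le H(1_E)$. Thus $\Delta(F)\ge0$, and (1) contradicts $H(F\mid z)\le1$. The case of $y$ is symmetric.

Consequently, for fixed $k$, each coordinate has a *$k$-quantile*: a nondecreasing function of that coordinate taking each value in $[k]$ with probability $1/k+o(1)$.

*Step 2: independent uniform points $p,p'$ satisfy*
$$\Pr[x<x',\ y<y',\ z\ge z']=o(1).\tag{2}$$

Fix $q$ and let $k=q^2$. Let $X,Y$ be $k$-quantiles of $x,y$, and let $Z$ be a $q$-quantile of $z$. We have $I(X;y)=\Delta(X)=o(1)$, and likewise $I(Y;x)=o(1)$. By Pinsker's inequality, $(X,Y)$ is asymptotically uniform on $[k]^2$.

Given $y$, the pair $(X,Z)$ lies on a chain in $[k]\times[q]$, so it takes fewer than $k+q$ values. The same holds for $(Y,Z)$ given $x$. Since $\Delta((X,Y,Z))\le o(1)$,
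$$H(Z\mid X,Y)\le2\log(k+q)-2\log k+o(1)=O(1/q)+o(1).$$
Call an event *rare* if it has probability $O(1/q)+o(1)$. The most likely value of a random variable fails with probability at most its entropy. So there is a function $f$ for which $Z\ne f(X,Y)$ is rare.

Draw $p''$ uniformly among the points with the same $y$ as $p$. Since $I(X;y)=o(1)$, the triple $(X,X'',Y)$ is asymptotically uniform on $[k]^3$. By the packing property, $X<X''$ implies $Z\le Z''$. Hence, for uniform $i,i',j\in[k]$, it is rare that $i<i'$ and $f(i,j)>f(i',j)$. The symmetric statement holds for the second argument of $f$.

Now take independent $p,p'$. The tuple $(X,Y,X',Y')$ is asymptotically uniform, and the events $X=X'$, $Y=Y'$ and $Z=Z'$ are rare. Outside a rare event, $x<x'$ and $y<y'$ therefore imply
$$Z=f(X,Y)\le f(X',Y)\le f(X',Y')=Z'\quad\text{and}\quad Z\ne Z',$$
so $z<z'$. As $q$ is arbitrary, (2) follows.

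*Step 3: passing to a limit.* Now let $X,Y$ be $3$-quantiles. The *profile* $\pi_z$ is the distribution of $(X,Y)$ given $z$. It is a random point of a compact simplex, so we may assume its law converges weakly to a law $\Pi$.

Every profile in the support of $\Pi$ is supported on a chain of $[3]^2$, because this is a closed condition. The average profile has uniform marginals. Since $\Delta(X),\Delta(Y)\ge0$, inequality (1) gives
$$\mathbb E_{\pi\sim\Pi}H_\pi(X)\ge0.49\log3,\qquad\mathbb E_{\pi\sim\Pi}H_\pi(Y)\ge0.49\log3.\tag{3}$$

Let $u(\pi,\pi')$ be the probability that a point drawn from $\pi$ is strictly smaller in both coordinates than an independent point drawn from $\pi'$. By symmetry and (2),
$$\mathbb E[u(\pi_z,\pi_{z'})\,u(\pi_{z'},\pi_z)]\le2\,\mathbb E[u(\pi_z,\pi_{z'})1_{z\ge z'}]=o(1).$$
By continuity, $u(\pi,\pi')u(\pi',\pi)=0$ for all $\pi,\pi'$ in the support of $\Pi$. This has two consequences for these profiles.

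- Taking $\pi'=\pi$, the two ends of the chain supporting $\pi$ share a coordinate. So $X$ or $Y$ is constant under $\pi$. Call $\pi$ *horizontal* if $Y$ is constant, and *vertical* otherwise.
- The supports $[3]\times\{2\}$ and $\{2\}\times[3]$ cannot both occur. By symmetry, assume the second does not.

*Step 4: the contradiction.* Let $\alpha$ be the probability of a horizontal profile, and $\gamma$ the probability of a vertical profile with $X=2$. The first inequality in (3) gives $\alpha\ge0.49$. The second gives
$$(1-\alpha-\gamma)\log3+\gamma\ge0.49\log3,$$
so $\alpha\le0.51$ and $\gamma<0.06$.

The average horizontal profile thus has $\Pr[X=2]=(1/3-\gamma)/\alpha>1/2$. A distribution on three values with one mass above $1/2$ has entropy at most $3/2$. By concavity,
$$\mathbb E\,H_\pi(X)\le0.51\cdot1.5=0.765<0.49\log3,$$
contradicting (3). ∎

*Proof of Theorem 1.3.* Define
$$\Phi(T)=H(p\mid z)-0.49\,H(p)-A\,I(x;y).$$
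We show $\Phi(T)\le\log A$ by induction on $|T|$. This is clear for $|T|\le A$.

Otherwise take $F$ from Lemma 3.2. Conditioned on $F$, the point $p$ is uniform on a smaller packing $T_F$. Since $I(x;y)=H(x)+H(y)-H(p)$, the chain rule gives $I(x;y)-I(x;y\mid F)=\Delta(F)$. Therefore
$$\Phi(T)-\mathbb E\,\Phi(T_F)=H(F\mid z)-0.49\,H(F)-A\,\Delta(F)\le0,$$
which completes the induction.

For $T\subseteq[N]^3$ we have $H(p\mid z)\ge\log|T|-\log N$ and $I(x;y)\le2\log N-\log|T|$. Hence
$$(A+0.51)\log|T|\le(2A+1)\log N+\log A.$$
The theorem follows with $\eta=0.02/(A+0.51)$. ∎

*Proof of Lemma 3.1.* Fix an integer $b>26/\eta$. Every element lies on at most three lines, so there are at most $3WL$ lines. Each iteration can be carried out by a longest-chain computation in every interval, so the time is $W^{O(1)}$.

Any two lines share fewer than $L$ elements. Indeed, a new line $\ell'$ can meet an old line $\ell$ only if $|\ell\cap I_{\ell'}|<L$.

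*The cover.* Let $I$ be an interval of size at most $W$. For each line $\ell$, the elements of $\ell\cap I$ are consecutive in $\ell$. If there are at least $L$ of them, they meet at most $3|\ell\cap I|/L$ groups. As $\sum_\ell|\ell\cap I|\le3W$, at most $9W/L$ groups contain all $I$-covered elements of $I$. The stopping rule now gives property 2.

*The joints.* Suppose $|J|>W^2/L$. Discard the first $\lfloor W/(6L^2)\rfloor$ joints of every line. At least $W^2/(2L)$ joints remain. For each remaining joint $u$, name its lines $\ell_1(u),\ell_2(u),\ell_3(u)$.

Let $\ell$ be one of these lines. It has $\Omega(W/L^2)$ joints below $u$, so $\Omega(W/L^3)$ other lines meet $\ell$ below $u$. At most $3W/L^4$ lines have more than $L^4$ elements in $I_\ell$. Thus $\Omega(W/L^3)$ lines $\ell^*$ meet $\ell$ below $u$ and satisfy $|\ell^*\cap I_\ell|\le L^4$.

A *ruler* is drawn by making the following uniform choices:

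- a line $\ell^*=(e_1<e_2<\cdots)$;
- a residue modulo $L^4$;
- for each index $s$ with that residue, one of the at most three lines through $e_s$.

The ruler *reads $(u,\ell)$ at position $s$* if $\ell$ was chosen at $e_s$, $e_s\le u$, and $|\ell^*\cap I_\ell|\le L^4$. By the count above, it reads a given pair $(u,\ell_i(u))$ at some position with probability $\Omega(L^{-8})$.

The position determines $\ell$. Let $a(u)$ be the number of elements of $\ell^*$ that are at most $u$; this is nondecreasing in $u$. The elements $e_s,\dots,e_{a(u)}$ lie between $e_s\in\ell$ and $u\in\ell$, and hence in $I_\ell$. Therefore
$$s\le a(u)<s+L^4.\tag{4}$$

Draw three independent rulers. For some outcome, there are $\Omega(W^2/L^{25})$ joints $u$ such that, for each $i$, ruler $i$ reads $(u,\ell_i(u))$ at a position $s_i(u)$. A joint has two lines in common with fewer than $3L$ other joints. So we can greedily keep $\Omega(W^2/L^{26})$ of them, no two of which lie on two common lines.

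Suppose distinct kept joints satisfy $s_j(u)=s_j(u')$. Then $\ell_j(u)=\ell_j(u')$, so they are comparable, say $u<u'$. For $i\ne j$ we have $\ell_i(u)\ne\ell_i(u')$, and so $s_i(u)\ne s_i(u')$. Applying (4) to ruler $i$,
$$s_i(u')>a(u')-L^4\ge a(u)-L^4\ge s_i(u)-L^4.$$
The two positions are congruent modulo $L^4$, so $s_i(u')>s_i(u)$.

The triples $(s_1(u),s_2(u),s_3(u))$ are therefore distinct and form a tripod packing in $[W]^3$. Theorem 1.3 gives $W^2/L^{26}=O(W^2/L^{b\eta})$, which is false for large $L$. ∎

## 4 A Cutting Below the Square Root

Lemma 2.9 shrinks a graph by a factor $\Lambda$ while cutting a thin path into about $\sqrt\Lambda$ pieces. We now lower this exponent at the cost of constant overlap.

**Theorem 4.1 (Cutting).** *There are a constant $c>0$, a parameter $\Lambda=2^{\Theta(\sqrt{\log n})}$ and an algorithm $\mathrm{Cut}(G,N)$ with the following guarantee. If $G$ has at most $N$ vertices, it returns cells of size at most $N/\Lambda$ with overlap $O(1)$. Every $N/(6\Lambda)$-thin path has at most $\Lambda^{1/2-2c}$ pieces in expectation. The work is $\Lambda^{O(1)}\|G\|$ and the span is $\Lambda^{O(1)}R$.*

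The algorithm iterates Algorithm 2. With $b$ from Lemma 3.1, set
$$g=2^{\lceil\sqrt{\log n}\rceil},\qquad L=g^{14},\qquad W=L^b,\qquad\kappa=W/g^5.$$

> **Algorithm 2: CutStep($G,N$)**
>
> 1. Let $\theta=N/(6\kappa^4)$, and choose $r\in[3R,4R)$ uniformly.
> 2. Take a $(V,N/\kappa,r)$-labeling. Its label classes are the *coarse boxes* $\mathcal B$.
> 3. With fresh pivots, take a $(V,N/(\kappa g),r)$-labeling. Its label classes are the *fine boxes*.
> 4. Run $\mathrm{Refine}(\cdot,\mathcal B,N/(\kappa^2g))$ on $G$ and on its reverse. For each resulting cell $S$, output $\mathrm{SqrtCut}(G[S],S,\theta)$.
> 5. For each fine box $B$, output $\mathrm{SqrtCut}(G[B],B,\theta)$.
> 6. Let $\mathcal Y$ be the set of fine boxes $B$ with $N/(\kappa^2g^4)\le|B|\le Ng^2/\kappa^2$, ordered by their labels. Run $\mathrm{Cover}(\mathcal Y)$.
> 7. For $J$ and for each group, let $U$ be the union of its boxes, and output $\mathrm{SqrtCut}(G,U,\theta)$.

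### 4.1 Overview

Define the *cost* of a vertex set as $\nu(U)=\sqrt{|U|/N}$. By Lemma 2.9, covering a path by sets $U_i$ gives about $\kappa^2\sum_i\nu(U_i)$ pieces. The trivial cover has cost $1$, and we want polynomially less.

In the critical case there are about $\kappa^2$ equally large boxes, and the path visits about $\kappa$ of them. Using the boxes one by one again costs about $1$. However, a group of $L$ boxes costs only $\sqrt L$ times as much as a single box. Covering the path by groups therefore saves a factor of about $\sqrt L$.

Lemma 3.1 supplies these groups if the path lies in a small interval. We show that it does, apart from a prefix and a suffix that Line 4 handles.

### 4.2 Formal Analysis

Fix a $\theta$-thin path $P$ with $w(P)\le R/\kappa^2$. The sets $\mathrm{Anc}(\cdot)$ refer to the coarse boxes.

**Definition 4.2 (Success Event).** Lines 1–3 are *successful* if Observation 2.6(a) holds for both labelings and the following holds both in $G$ and in its reverse: for every subpath $P'$ of $P$, if $|\mathrm{Anc}(P')|>N/(\kappa g)$, then $\mathrm{Anc}(P')$ contains a fine pivot.

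The fine pivots are independent of the coarse boxes, and there are at most $n^2$ subpaths. So this event holds w.h.p.

**Lemma 4.3 (Correctness).** *In the cutting returned by Algorithm 2, the path $P$ has $\tilde O(\kappa^2/\sqrt g)$ pieces in expectation.*

*Proof.* Split $P$ at every edge that violates a coarse or fine pivot. There are $\tilde O(\kappa g)$ pivots, so the expected number of such edges is $\tilde O(g/\kappa)\le1$. It suffices to fix a successful outcome of Lines 1–3 and prove the bound for one resulting subpath $P'$.

Both labels are nondecreasing along $P'$. Hence $P'$ visits $\tilde O(\kappa)$ coarse boxes and $\tilde O(\kappa g)$ fine boxes, each in one contiguous stretch.

Let $u$ be the first vertex of $P'$ whose coarse box contains a fine pivot $p$ with $\mathrm{dist}(p,u)\le3R$. Let $u'$ be the last vertex whose coarse box contains a fine pivot $p'$ with $\mathrm{dist}(u',p')\le3R$.

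*The prefix and suffix.* Let $P_0$ be the part of $P'$ strictly before $u$, or all of $P'$ if $u$ does not exist. Then $\mathrm{Anc}(P_0)$ contains no fine pivot, so it has at most $N/(\kappa g)$ vertices. By Lemma 2.8, Refine cuts $P_0$ into $\tilde O(\kappa)$ pieces in expectation, with cells of size at most $6N/(\kappa^2g)$. By Lemma 2.9, Line 4 cuts each of these into $\tilde O(\kappa/\sqrt g)$ pieces. The total is $\tilde O(\kappa^2/\sqrt g)$.

The same argument in the reverse graph handles the part after $u'$. If these two parts cover $P'$, we are done. Otherwise the subpath $M$ from $u$ to $u'$ remains.

*The middle lies in a small interval.* Let $K=\mathrm{Out}(p)\cap\mathrm{In}(p')$. Since $p$ and $p'$ are fine pivots, $K$ is a union of fine boxes. It contains every fine box whose label lies between the labels of two of its boxes. It also contains $M$, because $p\to u$, $u'\to p'$, and labels are nondecreasing along $M$.

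The vertices $p,u$ have the same coarse label, as do $p',u'$. Every vertex of $\mathrm{Out}(u)\cap\mathrm{In}(u')$ is a bridge of $P$. Observation 2.6(a) therefore gives
$$|K|\le\theta+2N/\kappa\le3N/\kappa.$$
So the boxes of $\mathcal Y$ visited by $M$ form a chain inside an interval with at most $3\kappa g^4\le W$ elements. Also $|\mathcal Y|\le\kappa^2g^4\le W^2$, so Lemma 3.1 applies.

*A cheap cover of the middle.* We cover $M$ by the following sets from Lines 5 and 7.

- Visited boxes too small for $\mathcal Y$. Each costs at most $1/(\kappa g^2)$, for a total of $\tilde O(1/g)$.
- Visited boxes too large for $\mathcal Y$. Each has $\nu(B)\ge g/\kappa$ and lies in $K$. Their total cost is at most $(\kappa/g)\sum\nu(B)^2\le3/g$.
- The at most $9W/L$ groups from Lemma 3.1. Each costs at most $\sqrt L\,g/\kappa$, for a total of at most $9g^6/\sqrt L=9/g$.
- The union of the boxes in $J$. It costs at most $(W/\sqrt L)(g/\kappa)=1/g$.
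- The at most $W/L$ remaining visited boxes of $\mathcal Y$. Their total cost is at most $g^6/L\le1/g$.

The total cost is $\tilde O(1/g)$. Each fine box lies in at most five of these sets. So the numbers $t$ of maximal subpaths of $M$ inside them sum to $\tilde O(\kappa g)$. By Lemma 2.9, $M$ has $\tilde O(\kappa g+\kappa^2/g)=\tilde O(\kappa^2/g)$ pieces in expectation. ∎

**Lemma 4.4 (Work and Span).** *Algorithm 2 returns cells of size at most $N/\kappa^4$ with overlap at most $7$. Its work is $\kappa^{O(1)}\|G\|$ and its span is $\kappa^{O(1)}R$.*

*Proof.* The cells have size at most $6\theta$. Lines 4, 5 and 7 contribute overlap at most $2$, $1$ and $4$. Every labeling has $\kappa^{O(1)}$ pivots. The calls on induced subgraphs involve graphs of total size at most $3\|G\|$, and there are $\kappa^{O(1)}$ calls on $G$ or its reverse. Cover runs sequentially in time $\kappa^{O(1)}$. All calls to SqrtCut run in parallel. ∎

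*Proof of Theorem 4.1.* Let $T=336b$ and $\Lambda=\kappa^{4T}$. Apply CutStep to $G$, then to the subgraph induced by each cell, and so on for $T$ rounds. The size bound drops by a factor $\kappa^4$ each round. The overlap is at most $7^T=O(1)$, and Lemma 4.4 gives the size, work and span.

Split an $N/(6\Lambda)$-thin path into at most $\kappa^2+1\le\kappa^3$ subpaths of weight at most $R/\kappa^2$. Lemma 4.3 applies to these subpaths and to their pieces in all later rounds. Since $\kappa\le g^{14b}$, each round multiplies the expected number of pieces by at most
$$\kappa^2g^{-1/4}\le\kappa^{2-1/(56b)}.$$
The final expectation is at most $\kappa^3\cdot\kappa^{2T-6}=\Lambda^{1/2-2c}$, where $c=3/(8T)$. ∎

## 5 From Cuttings to Shortest Paths

Both main theorems follow from one trade-off.

**Theorem 5.1 (Trade-Off).** *Let $\delta>0$ be a constant and let $n\ge n_1\ge n_2\ge1$. Negative-Weight SSSP can be solved w.h.p. with work*
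$$\tilde O(m)+\big(\min(m,nn_1)+nn_2^{\omega-1}\big)\,2^{O(\sqrt{\log n})}$$
*and span*
$$O\big(n^\delta\,(n/n_1)^{1/2}\,(n_1/n_2)^{1/2-2c}\big).$$

### 5.1 Overview

We add shortcut edges recursively. A path with many bridges is shortcut through a sampled hub, and a thin path is cut into pieces inside smaller cells. Hubs and the repeated doubling of the hop range follow [CFR20], and the rounding follows [KS97]. Finishing small cells by matrix multiplication follows [ABPS26, HLMT26].

Put $N_0=n$ and $N_{j+1}=N_j/\Lambda_j$. There are two kinds of levels.

- While $N_j>n_1$, level $j$ is *weak*. It uses $\Lambda_j=\lceil\log n\rceil^{C'}$, for a large constant $C'=C'(\delta)$, and cuts a cell $S$ by $\mathrm{SqrtCut}(G[S],S,N_{j+1}/6)$.
- After that, while $N_j>n_2$, level $j$ is *strong*. It uses $\Lambda_j=\Lambda$ and cuts $S$ by $\mathrm{Cut}(G[S],N_j)$.

Let $h\le\lceil\log n\rceil$ be the number of levels. Let $\rho_j\ge1$ be our bound on the expected number of pieces of an $N_{j+1}/6$-thin path at level $j$. It is $\Lambda^{1/2-2c}$ on strong levels. On weak levels it is $\tilde O(\sqrt{\Lambda_j})$, with a hidden factor independent of $C'$.

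For a sufficiently small $\varepsilon=\Theta(1/\log^2n)$, set
$$\Gamma=\Big\lceil\frac{100\log n}{\varepsilon}\Big\rceil,\quad q_j=\lceil(1+\Gamma)\rho_j\rceil,\quad R_j=\prod_{i=j}^{h-1}q_i,\quad Q=R_0,\quad D=\Gamma Q.$$

> **Algorithm 3: Shortcut($G$)**
>
> 1. Let $V$ be the only cell of level $0$.
> 2. For $j=0,\dots,h-1$, and for each cell $S$ of level $j$ in parallel:
>    - Make each vertex of $S$ a *hub* with probability $\min(1,6C\log n/N_{j+1})$.
>    - Search from and to each hub in $G[S]$ with radius $6D$. Add an edge for every distance found, with that distance as its weight.
>    - Cut $S$ as specified above, with $R=R_j$, to obtain cells of level $j+1$.
> 3. In each cell $S$ of level $h$, apply Lemma 2.3 to $G[S]$ and add an edge for every finite estimate.

### 5.2 Formal Analysis

The added edges never decrease distances.

**Lemma 5.2 (Correctness).** *Fix a path $P$ with $w(P)\le D$. With probability at least $1/3$, after Algorithm 3 its endpoints are joined by a path with at most $24Q$ edges and weight at most $(1+\varepsilon)w(P)+\varepsilon D$.*

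*Proof.* We follow pieces through the levels, starting with $P$ as the only piece of level $0$. A single vertex, or a piece of level $h$, is *final*.

Any other piece $P'$ of level $j$ lies in a cell $S$. Split it into at most $1+w(P')/R_j$ subpaths of weight at most $R_j$. If one of these is not $N_{j+1}/6$-thin in $G[S]$, declare $P'$ final. Otherwise, the pieces of these subpaths in the cutting of $S$ become pieces of level $j+1$.

Let $p_j$ count the pieces of level $j$. We claim $\mathbb E p_j\le Q/R_j$. This holds for $j=0$, and inductively
$$\mathbb E p_{j+1}\le\rho_j\big(\mathbb E p_j+D/R_j\big)\le\rho_j(1+\Gamma)Q/R_j\le Q/R_{j+1}.$$

Consider a final piece from $s$ to $t$ at level $j<h$ that is not a single vertex. W.h.p. some hub $z$ is a bridge of its non-thin subpath. That subpath has weight at most $R_j$ and contains vertices $u,v$ with $\mathrm{dist}_{G[S]}(u,z)\le5R_j$ and $\mathrm{dist}_{G[S]}(z,v)\le5R_j$. The searches at $z$ therefore reach $s$ and $t$. The resulting route $s,z,t$ is at most $11R_j$ heavier than the piece.

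A piece of level $h$ can be replaced by at most one edge, losing a factor $1+\varepsilon$.

The final pieces partition $P$. Replacing all of them, and keeping the edges between them, uses at most $3\sum_jp_j$ edges. This is at most $6Q$ in expectation, since $q_j\ge2$. The expected additive error is at most $\sum_{j<h}11R_j\,\mathbb Ep_j\le11hQ$.

By Markov's inequality, with probability at least $1/2$ neither quantity exceeds four times its bound. Since $44hQ\le\varepsilon D$ and the hubs succeed w.h.p., the lemma follows. ∎

**Lemma 5.3 (Work and Span).** *W.h.p., Algorithm 3 meets the work and span bounds of Theorem 5.1 and adds at most $nn_2\,2^{O(\sqrt{\log n})}$ edges.*

*Proof.* A cell of level $j$ has $\tilde O(\Lambda_j)$ hubs. On weak levels the cells are disjoint and $\Lambda_j$ is polylogarithmic. These levels take work $\tilde O(m)$ and add $\tilde O(n)$ edges.

There are $O(\sqrt{\log n})$ strong levels, so the overlap never exceeds $2^{O(\sqrt{\log n})}$. Their cells have at most $n_1$ vertices. The induced subgraphs thus have total size at most $\min(m,nn_1)\,2^{O(\sqrt{\log n})}$, and processing them costs another factor $\Lambda^{O(1)}=2^{O(\sqrt{\log n})}$. These levels add $n\,2^{O(\sqrt{\log n})}$ edges.

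Line 3 takes work $\tilde O(n_2^{\omega-1})$ and adds at most $n_2$ edges per occurrence of a vertex in a cell. This proves the bounds on work and edges.

The span is $Q\,n^{o(1)}$. For $C'$ large enough, $q_j\le\Lambda_j^{1/2+\delta/2}$ on weak levels. On strong levels $q_j=\tilde O(\Lambda^{1/2-2c})$, and the hidden factors multiply to $n^{o(1)}$. Each of the two phases overshoots its target size by a factor $n^{o(1)}$. Hence
$$Q\le n^{\delta/2+o(1)}(n/n_1)^{1/2}(n_1/n_2)^{1/2-2c}.\qquad∎$$

*Proof of Theorem 5.1.* We first approximate distances for positive weights. Let $\beta=24Q$, so that $2\beta\le\varepsilon D$.

Run $\lceil\log n\rceil$ rounds. In each round, consider every power of two $M$ from $1$ to a sufficiently large polynomial in $n$. Put $\mu=2M/D$, and replace each weight $w$ of the current graph by $\lceil w/\mu\rceil$. Run $O(\log n)$ independent copies of Algorithm 3 on this rounded graph. At the end of the round, add all resulting edges to the current graph, with their weights multiplied by the corresponding $\mu$. No distance decreases.

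Take a path $P$ with at most $2\beta$ edges and $M/2<w(P)\le M$. Its rounded weight is at most $w(P)/\mu+\varepsilon D\le D$. By Lemma 5.2, w.h.p. the round creates a replacement with at most $\beta$ edges and weight at most
$$(1+\varepsilon)\big(w(P)+\varepsilon\mu D\big)+\varepsilon\mu D\le(1+11\varepsilon)\,w(P).$$

Apply this to a lightest path with at most $2\beta$ edges for every pair of vertices. By induction, after round $i$ every original shortest path with at most $2^i$ edges has a replacement with at most $\beta$ edges and stretch $(1+11\varepsilon)^i$. For the inductive step, concatenate the replacements of its two halves.

After the last round, round the weights once more for each $M$ and search from the source with radius $D$. The least rescaled estimate at each vertex is a $(1+O(\varepsilon\log n))$-approximation of its distance. This is the accuracy that Lemma 2.2 requires.

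There are polylogarithmically many calls to Algorithm 3, each on a graph with at most $m+nn_2\,2^{O(\sqrt{\log n})}$ edges. Since $n_2\le n_2^{\omega-1}$, Lemma 5.3 gives the claimed work and span.

Finally, apply Lemmas 2.2 and 2.1. To do so, fix all parameters once, using the bound $\tilde O(n)$ on the number of vertices in any oracle call. On a graph with $n'$ vertices and size $m'$, the span bound and failure probability are unchanged. All work is charged to vertices and edges that are present, so the work is
$$\tilde O(m')+\big(\min(m',n'n_1)+n'n_2^{\omega-1}\big)\,2^{O(\sqrt{\log n})}.$$
This is superadditive in $(n',m')$, as Lemma 2.1 requires. The polylogarithmic overhead in span is absorbed by starting with a smaller $\delta$. ∎

*Proof of Theorem 1.1.* Take $n_1=n$, $n_2=1$ and $\delta=c$ in Theorem 5.1. ∎

*Proof of Theorem 1.2.* Let $d=m/n$. If $d\le n^\delta$, the algorithm of [FHL+25] already has span $O(n^{1/2+2\delta}d^{-\xi})$.

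Otherwise take $n_1=d/n^\delta$ and $n_2=n_1^{1/(\omega-1)}$ in Theorem 5.1. The work is $\tilde O(m)+mn^{-\delta}2^{O(\sqrt{\log n})}=\tilde O(m)$. The exponent of $n_1$ in the span is
$$-\frac12+\Big(\frac12-2c\Big)\frac{\omega-2}{\omega-1}\le-\xi,$$
so the span is again $O(n^{1/2+2\delta}d^{-\xi})$. Replacing $\delta$ by $\delta/2$ finishes the proof. ∎
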